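\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{prblm}[thrm]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\bb}{\mathrm B}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Anomalous dissipation in incompressible magnetohydrodynamics\\ driven by spatially smooth controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This work shows that small controls, bounded in every spatial $C^m$-norm, can make three-dimensional incompressible magnetohydrodynamics (MHD) dissipate nearly all of its energy in unit time, along a sequence of vanishing viscosities and resistivities. The initial state is smooth, and neither it nor the controls depend on the diffusion coefficients. The core of the proof is a controlled trajectory of planar ideal MHD that mixes a passive scalar to infinitely fine scales in finite time. It is built from a cascade in which the two Elsasser fields take turns at stretching each other. A uniform magnetic field moves one of them relative to the other, and a rapid jitter of this motion suppresses the back-reaction.
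\end{abstract}

\section{Introduction}

We study an incompressible conducting fluid with velocity $u$, magnetic field $B$, and total pressure $p$, acted on by controls $\xi$ and $\eta$:
\begin{equation}\label{mhd}
\begin{gathered}
\partial_tu-\nu\Delta u+u\cdot\nabla u-B\cdot\nabla B+\nabla p=\xi,\\
\partial_tB-\nu\Delta B+u\cdot\nabla B-B\cdot\nabla u=\eta,\qquad \dv u=\dv B=0.
\end{gathered}
\end{equation}
The number $\nu\ge0$ is both the viscosity and the resistivity. The energy $\frac12(\|u\|_2^2+\|B\|_2^2)$ is dissipated at the rate $\nu(\|\nabla u\|_2^2+\|\nabla B\|_2^2)$.

For $\nu=0$, Rissel \cite{R} proved that localized controls connect regular planar states, subject to a flux condition, along regular trajectories. This line of research goes back to J.-L.~Lions, who asked how controllability is related to turbulence \cite{L}. The basic empirical fact about turbulence, called its zeroth law, is that the dissipation stays positive as $\nu\to0$ although the fluid is stirred smoothly; see \cite{MP} for numerical evidence in MHD. We prove that controls as regular as those in \cite{R} can produce this behavior.

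\paragraph{Notations.} We write $\T=\R/\mathbb Z$, $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\curl=\nabla^\perp\cdot$. The $L^p$-norm is $\|\cdot\|_p$, and $\mathbb P$ is the Leray projection. Discs are denoted by $\bb(x,r)$, or by $\bb_r$ if $x=0$. The Elsasser fields of a planar solution are $z^\pm=u\pm B$. For $\nu=0$ they obey
\[
\partial_tz^\pm+z^\mp\cdot\nabla z^\pm+\nabla p=\xi\pm\eta.
\]

\subsection{Anomalous dissipation}

\begin{thrm}[Main result I]\label{main1}
Given $\varepsilon>0$ and $m\in\mathbb N$, there exist divergence-free $u_0,B_0\in C^\infty(\T^3)$ of energy $1$, controls
\[
\xi,\eta\in C^0([0,1];C^\infty(\T^3)),\qquad \dv\eta=0,\qquad \sup_t\|(\xi,\eta)(t)\|_{C^m}\le\varepsilon,
\]
and a sequence $\nu_n\to0$ with the following properties. For every $\nu>0$, the system \eqref{mhd} with these data and controls has a unique solution $(u^\nu,B^\nu)\in C^0([0,1];C^\infty(\T^3))$, and
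\[
\liminf_{n\to\infty}\ \nu_n\int_0^1\big(\|\nabla u^{\nu_n}\|_2^2+\|\nabla B^{\nu_n}\|_2^2\big)\,dt\ge1-\varepsilon.
\]
\end{thrm}

The ideal system loses the same energy at its first singular time.

\begin{thrm}[Main result II]\label{main2}
The data and controls in Theorem \ref{main1} can be chosen so that, in addition, \eqref{mhd} with $\nu=0$ has a bounded smooth solution on $\T^3\times[0,1)$ whose energy stays above $1-\varepsilon$, and which converges weakly in $L^2$, as $t\uparrow1$, to a state of energy at most $\varepsilon$.
\end{thrm}

\begin{rmrk}
The solutions do not depend on $x_3$, and the controls are horizontal. The horizontal part of the ideal solution has compact support in $(0,1)^2$. After a dilation, it therefore solves the interior-controlled system of \cite{R} in any container and for any control zone. The controls are smooth in time on $[0,1)$, but at $t=1$ we obtain only continuity in time.
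\end{rmrk}

\begin{prblm}
Does Theorem \ref{main1} hold in the full limit $\nu\to0$, for controls that are smooth in time up to $t=1$, or with $\eta=0$? Does it hold on $\T^2$?
\end{prblm}

\subsection{Background and approach}

Exact controllability of ideal MHD was first obtained in channels \cite{RW,KNV}, then in curved planar domains \cite{R} and in three dimensions \cite{KO}. These works rely on Coron's return method \cite{C}. Degenerate magnetic forcing is treated in \cite{DRX}. Controlled Euler flows are used in \cite{KNRT} to enhance the relaxation of a diffusing scalar.

For the forced Navier--Stokes system, anomalous dissipation was established by Bru\`e and De Lellis \cite{BD}; see also \cite{BCCDS,Ch}. Their solutions consist of a planar flow and a passively advected third component, and we adopt this structure. Their forces depend on the viscosity and are bounded only in H\"older spaces below Lipschitz. A smooth force cannot work for such solutions, because it keeps the planar Euler flow smooth. Convex integration gives weak solutions of ideal MHD that do not conserve energy \cite{BBV,FLS}, without showing that they arise from fixed smooth data as $\nu\to0$. We know of no earlier proof of anomalous energy dissipation, for MHD or for Navier--Stokes, with fixed smooth data and a fixed spatially smooth force.

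C\'ordoba and Mart\'inez-Zoroa \cite{CM} showed that a force in $L^\infty_tC^\infty_x$ creates a singularity in the porous media equation. Their method has since led to further blow-up results, for instance \cite{ABC,Z}; for three-dimensional ideal MHD, see \cite{M3}. We borrow from \cite{CM} the principle that each layer of a cascade amplifies a much finer seed, which is so small that a smooth force can supply it. Blow-up at one point does not suffice for our purpose: the cascade has to act on most of the fluid at every scale.

Our construction starts from two facts. Elsasser fields with disjoint supports do not interact, and a uniform magnetic field translates one of them relative to the other. Suppose that $z^+$ contains narrow strips of horizontal and vertical shear waves. We inject a seed into $z^-$ and move it through these strips in alternation, so that its gradient grows exponentially. Three further ingredients make this step repeatable.
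\begin{itemize}
\item The seed eventually has a far larger gradient than the waves that stretch it. A rapid jitter of the relative position averages out its effect on them.
\item The waves have tent-shaped profiles. Hence almost all particles are stretched at the maximal rate, and the seed turns into a new array of tent waves. Alternating shears of this type come from the mixing literature \cite{DEIJ,ELM}, and so do the random phases \cite{P}.
\item The controls cancel the low frequencies of the nonlinearity. This gives the pressure a finite range, so the new waves can be parked away from the old ones.
\end{itemize}
The roles of $z^+$ and $z^-$ are then exchanged.

\subsection{Organization}

Section \ref{s2} reduces both main results to the planar Theorem \ref{planar}. Section \ref{s3} deduces the latter from Theorem \ref{stage}, which describes one stage of the cascade and is proved in Section \ref{s4}.

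\section{Mixing implies dissipation}\label{s2}

All scales are expressed through
\[
a_n=\exp(\exp(3^n)).
\]
Thus $\log a_{n+1}=(\log a_n)^3$. For fixed $C,j$ and large $n$, we have $a_n^C\ll a_{n+1}$ and $a_{n+j}^C\ll\exp(a_{n-j})$. Let $M_nf(x)$ be the average of $f$ over the horizontal segment with center $x$ and length $\exp(-a_n^{7/10})$.

\begin{thrm}\label{planar}
Given $\varepsilon>0$ and $m\in\mathbb N$, there exist $N\in\mathbb N$ and a smooth solution $(u,B,p,\xi,\eta)$ of \eqref{mhd} with $\nu=0$ on $\R^2\times[0,1)$, supported in a fixed compact subset of $(0,1)^2$, such that
\[
\xi,\eta\in C^0([0,1];C^\infty),\qquad \|(\xi,\eta)(t)\|_{C^m}+\|(u,B)(t)\|_\infty\le\varepsilon.
\]
Moreover, for large even $n$, there are intervals $\cT_n\subset[0,1)$ of length $1/a_n$, tending to $1$, with two properties.
\begin{enumerate}
\item[(i)] Until the end of $\cT_n$,
\[
\|\nabla z^+\|_\infty\le a_{n-1}a_n,\qquad\|\nabla z^-\|_\infty\le a_{n-1}^2,\qquad\|\Delta z^\pm\|_2\le\exp(a_{n-1}).
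\]
\item[(ii)] If $0\le\nu\le\exp(-a_n^{1/2})$, the solution on $\T^2$ of
\begin{equation}\label{scalar}
\partial_t\theta+z^+\cdot\nabla\theta=\nu\Delta\theta,\qquad\theta(0)=\theta_0:=\sin(2\pi Nx_1),
\end{equation}
satisfies $\|M_n\theta(t)\|_2\le\varepsilon$ for all $t\in\cT_n$.
\end{enumerate}
\end{thrm}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Extend this trajectory and its controls periodically. Take $u_0=(u(0),c\theta_0)$ and $B_0=(B(0),-c\theta_0)$, where $c^2=2-O(\varepsilon^2)$ normalizes the energy.

For $\nu>0$, the planar system with data $(u,B)(0)$ has a global smooth solution \cite{ST}; call its Elsasser fields $z^\pm+y^\pm$. Let $\theta^\nu$ solve \eqref{scalar} with $z^++y^+$ in place of $z^+$. Adding the vertical components $c\theta^\nu$ and $-c\theta^\nu$ gives a smooth solution on $\T^3$, which is unique by the energy estimate. Its vertical components dissipate the amount $c^2(\frac12-\|\theta^\nu(1)\|_2^2)$.

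Let $\nu=\exp(-a_n^{2/3})$ with $n$ even. The equations for $y^\pm$ give
\[
\tfrac d{dt}\|y^\pm\|_2\le\|\nabla z^\pm\|_\infty\|y^\mp\|_2+\nu\|\Delta z^\pm\|_2.
\]
By (i) and Gr\"onwall's inequality for $\|y^+\|_2+a_n^{1/2}\|y^-\|_2$, we have $\|y^+\|_2\le\nu\exp(a_n^{3/5})$ until the end of $\cT_n$. Let $\theta$ solve \eqref{scalar}. Since $|\theta|\le1$, on the same time interval
\[
\|\theta^\nu-\theta\|_2^2\le\frac1{2\nu}\int\|y^+\|_2^2\,dt\le\nu\exp(2a_n^{3/5})\longrightarrow0.
\]
At some $t\in\cT_n$ we have $\|\nabla\theta\|_2^2\le a_n/\nu$. At this time, (ii) yields
\[
\|\theta\|_2\le\|M_n\theta\|_2+\exp(-a_n^{7/10})\|\nabla\theta\|_2\le\varepsilon+o(1).
\]
As $\|\theta^\nu\|_2$ is nonincreasing, Theorem \ref{main1} follows after reducing $\varepsilon$.

If $\nu=0$, then $\|\theta(t)\|_2$ is constant for $t<1$. Since $z^+$ is bounded, $\theta(t)$ has a weak limit as $t\uparrow1$. This is also the weak limit of $M_n\theta(t_n)$ for $t_n\in\cT_n$, so its norm is at most $\varepsilon$. This proves Theorem \ref{main2}.
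\end{proof}

\section{A cascade of shear waves}\label{s3}

\subsection{Setup}

Fix a closed square $\Omega\subset(0,1)^2$ with dyadic vertices and area close to $1$. The cascade starts at a large even index $n_0$, and always $n\ge n_0$. Constants do not depend on $n$ or $n_0$. At level $n$, the wavelength, amplitude, patch radius, and filter radius are
\[
\delta_n=\exp(-a_{n-3}^3),\qquad b_n=a_n\delta_n,\qquad R_n=a_{n+3}\delta_n,\qquad r_n=a_{n+3}^{1/3}\delta_n.
\]

\paragraph{Strips.} Let $d_n$ be the largest power of $2$ not exceeding $\delta_{n-2}^{1/2}$. Then $d_{n+3}\ll\delta_n$ and $R_n\ll2^{-n}d_{n+2}$. We divide each period $d_n$ into $2^n$ vertical strips, labeled by
\[
\iota_n(x)=\lfloor2^nx_1/d_n\rfloor\bmod2^n,
\]
and set
\[
P_n=\{\iota_n=0\}\cup\{\iota_n=1,\ \iota_{n+1}\ne-1\},\qquad Z_n=\{\iota_n\in\{-2,\dots,3\}\},
\]
\[
\Omega_n=(P_n\cap\Omega)\setminus\bigcup_{n_0\le j<n}Z_j.
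\]
The waves of level $n$ occupy $\Omega_n$, and all later waves avoid the buffer $Z_n$. The holes $\{\iota_n=1,\iota_{n+1}=-1\}$ will serve to create waves of two different directions.

\paragraph{Waves.} Fix a smooth function $\Theta_n$ with
\[
\Theta_n(\cdot+\tfrac12)=-\Theta_n,\qquad|\Theta_n'|\le1,\qquad\Theta_n'=1\ \text{ on }[a_{n+1}^{-1},\tfrac12-a_{n+1}^{-1}],
\]
and $\|\Theta_n\|_{C^m}\le C_ma_{n+1}^m$ for all $m$. We call the points of $\frac12\mathbb Z$ its \emph{corners}. An \emph{$n$-wave} is a field
\[
b_n\Theta_n(k\cdot x+c)\,e^\perp,\qquad e=k/|k|,\qquad\tfrac12\le\delta_n|k|\le2.
\]
It has \emph{type} $0$ or $1$ if the line $\R e$ makes an angle at most $\frac1{10}-\frac1n$ with the $x_2$-axis or the $x_1$-axis, respectively.

\begin{dfntn}
An \emph{$n$-mixer} is a smooth field $V=\nabla^\perp H$ with $\supp H\subset\Omega_n$,
\begin{equation}\label{size}
\|V\|_\infty\le a_{n+3}^{1/4}\delta_n,\qquad\|\nabla V\|_\infty\le a_{n-2}^3a_n,\qquad\|\nabla^2V\|_4\le\exp(a_{n-2}^2),
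\end{equation}
and $\|V\|_{H^m}\le\exp(\bar C_ma_{n+1})$ for all $m$, where the $\bar C_m$ are fixed, sufficiently large constants. A point $x$ is \emph{regular} for $V$ if
\begin{equation}\label{regular}
|V-V_x|+\delta_n|\nabla(V-V_x)|\le b_n/a_{n+1}\quad\text{in }\bb(x,R_n),
\end{equation}
where $V_x$ is some $n$-wave of type $\iota_n(x)$ if $x\in P_n$, and $V_x=0$ otherwise. The set of irregular points is $I(V)$.
\end{dfntn}

To obtain a first mixer $V_{n_0}$, take the periodic stream function of one wave of each type. Cut it off within the distance $\delta_{n_0}^{1/2}$ from the boundary of the corresponding part of $\Omega_{n_0}$. Then $I(V_{n_0})\subset E_{n_0}\cup\Omega^c$ for a set with $|E_{n_0}+\bb_{R_{n_0}}|\le1/a_{n_0-1}$.

\subsection{Convection strategy}\label{schedule}

In stage $n$, a mixer $v$ and a seed $w$ are displaced against each other by a shift $X(t)$. We describe each field in its own frame, and put
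\[
U=v(\cdot+X),\qquad W=w(\cdot-X).
\]
Thus $U$ advects $w$, and $W$ advects $v$.

Let $K=a_{n-1}$. A \emph{slot} is a time interval of length $\tau=K/a_n$. It is divided into \emph{ticks} of length $\beta=\tau/\lceil\tau a_{n+5}\rceil$. On each tick,
\begin{equation}\label{shift}
X(t)=\chi(t)(S+S'+h),\qquad|S'|\le r_n,\qquad|h|\le\delta_n^2.
\end{equation}
The \emph{base shift} $S$ and the \emph{offset} $S'$ are constant during a slot, whereas the \emph{jitter} $h$ depends on the tick. The smooth function $\chi$ takes values in $[0,1]$, vanishes near the ends of the tick, and obeys $|\chi''|\le C\beta^{-3}$. It equals $1$ on an interval of length $\beta-\beta^{3/2}$, the \emph{plateau}.

An \emph{ordinary sweep} consists of consecutive slots with
\[
S=-(i2^{-n}d_n,0),\qquad i=2^n-1,\,2^n-2,\dots,1.
\]
In a \emph{modified sweep}, $(2^{-n-1}d_{n+1},0)$ is subtracted from each $S$. Let $\cS_n$ consist of $0$ and all these base shifts. If $x\notin Z_n$ and $\iota_{n+1}(x)\ne-1$, then $x+S$ visits $P_n$ twice in every sweep, first with type $0$ and then with type $1$. The one exception is that, for $\iota_{n+1}(x)=0$, the second visit of a modified sweep falls into a hole.

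Stage $n$ has three parts:
\begin{enumerate}
\item $\lceil a_n^{3/4}\rceil$ ordinary sweeps with $S'=h=0$;
\item a pause $\cT_n$ of length $1/a_n$, with $X=0$;
\item $J-1$ ordinary sweeps followed by a modified one, where $J$ is the largest integer with
\begin{equation}\label{J}
(2K)^{2J}\delta_{n+1}\le\exp(-4a_{n-2}^2).
\end{equation}
\end{enumerate}
We have $J\le a_{n-2}^3/\log K$. The stage contains at most $a_n$ slots and lasts at most $a_n^{-1/5}$.

\begin{thrm}[cf.\ Section \ref{s4}]\label{stage}
Let $V$ be an $n$-mixer. There are offsets, jitters, smooth divergence-free fields $v,w$, and a pressure $\pi$ on stage $n$ with the following properties.
\begin{enumerate}
\item[(a)] In part 1, $(v,w)=(V,0)$. In part 2, $v=V$ and $\|w\|_{C^2}\le1$. Both fields are constant in time near the end of the stage.
\item[(b)] At all times, $\supp v\subset\Omega_n+\bb_{R_n}$ and $\supp w\subset\Omega_{n+1}$. The field $w$ obeys \eqref{size} with $n+1$ in place of $n$, and
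\begin{equation}\label{close}
\|v-V\|_\infty\le\delta_n^2,\qquad\|\nabla(v-V)\|_\infty\le a_{n+4}^{-1},\qquad\|\nabla^2v\|_4\le\exp(a_{n-1}^2).
\end{equation}
\item[(c)] The pressure is supported in $\Omega+\bb_{d_n}$. For every $m$, the residuals
\[
\partial_tv+W\cdot\nabla v+\nabla\pi,\qquad\partial_tw+U\cdot\nabla w+\nabla\pi(\cdot+X)
\]
are bounded in $C^m$ by a quantity depending only on $m,n$ and tending to $0$ as $n\to\infty$. Near the ends of the stage, they and $\pi$ vanish.
\item[(d)] The final value $V_{n+1}$ of $w$ is an $(n+1)$-mixer. There is a set $E_{n+1}$ with $|E_{n+1}+\bb_{R_{n+1}}|\le1/a_n$ such that
\[
I(V_{n+1})\subset E_{n+1}\cup\Omega^c\cup\bigcup_{n_0\le j\le n}Z_j\cup\big(I(V)-\cS_n+\bb_{R_n/5}\big).
\]
\end{enumerate}
\end{thrm}

The next lemma describes the effect of one slot. We use the convention $(e\otimes e^\perp)k=(e^\perp\cdot k)e$.

\begin{lmm}\label{slot}
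Assume \eqref{close} during a slot, and let $x_0+S$ be regular for $V$. Let $x(t)$ be a path in $\bb(x_0,R_n/2)$, and consider the equation $k'=-(\nabla U)^T(t,x(t))\,k$.
\begin{enumerate}
\item[(i)] Its propagator over any part of the slot is
\begin{equation}\label{oneslot}
\mathrm{Id}-\sigma\,e\otimes e^\perp+O(a_{n+1}^{-3/4}),\qquad|\sigma|\le K_*.
\end{equation}
Here $K_*=0$ if $x_0+S\notin P_n$. Otherwise, $e$ is the normal of the wave $V_{x_0+S}$, and $K_*\in[K/2,2K]$ is $\tau$ times its maximal slope.
\item[(ii)] In the latter case, suppose that $x(t)$ solves the integral form of $x'=U(t,x)$ up to an error $2\delta_n^2$. Suppose also that, at the start of the slot, the phase of the wave at $x+S+S'$ is at least $a_n/a_{n+1}$ away from the corners. Then \eqref{oneslot} holds for the whole slot with $\sigma=\pm K_*$, the sign being that of $\Theta_n'$ at this phase.
\end{enumerate}
\end{lmm}

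\begin{proof}
By \eqref{regular} and \eqref{close}, $\nabla U$ equals the gradient of the shifted wave on the plateaus, up to $O(a_n/a_{n+1})$. The rest of the slot has length $\beta^{1/2}\tau$. Hence $(\nabla U)^T$ is a multiple of the nilpotent matrix $e\otimes e^\perp$, plus an error with time integral $O(K/a_{n+1})$. Variation of constants costs a factor $O(K^2)$ and gives (i).

The wave has no component along $e$. Therefore the phase at $x(t)+X(t)$ stays, on the plateaus, within $O(K/a_{n+1})$ of the phase considered in (ii). So $\Theta_n'$ keeps the value $1$ or the value $-1$ there.
\end{proof}

\subsection{Completing the proof of Theorem \ref{planar}}

\paragraph{Step 1. Assembly.} Apply Theorem \ref{stage} to $V_{n_0},V_{n_0+1},\dots$. Place the stages consecutively so that they accumulate at $t=1$, and keep the state constant before the first one.

During stage $n$, let $v^+$ be the sum of the final values of $v$ from all completed even stages, plus the current $v$ if $n$ is even or the current $w$ if $n$ is odd. Define $v^-$ with the parities exchanged. Let $\chi_\Omega\in C_c^\infty((0,1)^2)$ equal $1$ near $\Omega$. With $Y=(-1)^nX$, set
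\[
z^+=v^+(\cdot+Y),\qquad z^-=v^--\nabla^\perp(\chi_\Omega\,Y'\cdot x^\perp).
\]
Near $\Omega$, the last term is the uniform field $-Y'$.

The field left over from a stage $j<n$ is at distance at least $2^{-j}d_j$ from all later fields, whereas $|Y|\le2d_n$. So it contributes no nonlinear terms. Consequently, $z^\pm$ solve the Elsasser system with a translate of $\pi$ as pressure. The forces are translates of the residuals in (c), together with $-\nabla^\perp(\chi_\Omega Y''\cdot x^\perp)$.

Since $|Y''|\le Cd_n\beta^{-3}\to0$, the forces tend to zero in every $C^m$ as $t\uparrow1$. The smallness assertions of Theorem \ref{planar} hold for large $n_0$, and $\dv\eta=0$ follows from the induction equation. Property (i) follows from (a) and (b).

\paragraph{Step 2. Exceptional sets.} Define
\[
F_j=(Z_j+\bb_{3d_{j+1}})\cup(E_j-\cS_j-\cS_{j+1}-\cS_{j+2}+\bb_{R_j}).
\]
Its area in the unit square is at most $C2^{-j}+C8^j/a_{j-1}\le C2^{-j}$. Iterating (d), and using $d_{j+3}\ll R_j$, we find
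\begin{multline}\label{unfold}
I(V_n)-\cS_n\subset(\Omega^c+\bb_{2d_{n_0}})\cup\bigcup_{j<n}(Z_j+\bb_{2d_{j+1}})\\
\cup\bigcup_{j\le n}(E_j-\cS_j-\cS_{j+1}-\cS_{j+2}+\bb_{R_j/2}).
\end{multline}

\paragraph{Step 3. Good particles.} Fix an even $n$, a time $t\in\cT_n$, and $\nu$ as in (ii). Let $\Psi$ be the inverse at time $t$ of the flow of $dx=z^+dt+\sqrt{2\nu}\,d\mathsf w$, where $\mathsf w$ is a Brownian motion. Then $\theta(t)=\mathbb E[\theta_0\circ\Psi]$. As in \cite{BBP}, we prove mixing for the individual realizations. Each realization preserves area. With probability tending to $1$, we have $\sqrt{2\nu}\sup_{[0,1]}|\mathsf w|\le\delta_n^2$; fix such a realization.

Let $x_l$ be the position of a particle at the start of stage $l\le n$. We discard the particle if $x_{n_0}$ is within $3d_{n_0}$ of $\Omega^c$, or if $x_l\in F_j$ for some $j,l$ with $|j-l|\le1$. By induction on $l$, a remaining particle never meets a leftover field, and it moves at most $r_l$ in stage $l$. By \eqref{unfold}, all points of $x_l+\cS_l$ are regular for $V_l$.

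In an odd stage $l$, the particle stays away from the shifted seed except between plateaus, because $x_l\notin Z_{l+1}$. Hence the time integral of $|\nabla z^+|$ along its path is at most $1/a_{l+1}$.

In an even stage $l$, the particle meets waves of types $0,1,0,1,\dots$. Group the positions $x_l$ into squares of side $R_l/8$, and use the waves of one particle for its whole group. We discard a particle if, in some slot, its initial phase is within $2a_l/a_{l+1}$ of a corner. By area preservation, this removes an area at most $Ca_l^2/a_{l+1}$.

Call the remaining particles \emph{good}. The discarded area is at most $1-|\Omega|+C2^{-n_0}$.

\paragraph{Step 4. Oscillation.} Choose $N\ge\delta_{n_0}^{-3}$. Follow the vector $(1,0)$ backward from time $t$ along a good particle. In a slot containing a wave, it is mapped by
\[
y\longmapsto y\mp K_*(e\cdot y)e^\perp,
\]
up to the error in \eqref{oneslot}. On the cone $|e\cdot y|\ge|y|/2$, this map expands by at least $K/8$ and contracts angles by $O(K^{-2})$. The logarithm of the expansion is a uniformly Lipschitz function of the direction. The image makes an angle $O(1/K)$ with $\R e^\perp$, so it lies in the cone of the preceding wave, which has the other type. Since the last wave has type $1$ and the first has type $0$, these cone conditions always hold, and $\partial_1\Psi$ is nearly horizontal.

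Let $x$ be the position of a good particle at time $t$. Suppose that the backward path of $x'$ stays within $\delta_l^2$ of that of $x$ in each stage $l$. Then it meets the same waves with the same signs. The errors in Lemma \ref{slot} and in the odd stages add up to at most $\sum_la_{l+1}^{-1/2}$. Since angles contract, the differences of the directions and of the logarithmic expansions are bounded in total by a constant times this sum. Thus
\begin{equation}\label{distortion}
|\partial_1\Psi(x')-\partial_1\Psi(x)|\le2^{-n_0}|\partial_1\Psi(x)|.
\end{equation}

A continuity argument shows that this applies on the horizontal segment $|x'-x|\le4/(N|\partial_1\Psi(x)|)$. Indeed, its backward image always has length $O(1/N)$. During a stage $l>n_0$, it is shorter by a further factor $2^{-a_{l-2}^{3/4}}\ll\delta_l^2$, owing to the preceding even stage.

On this segment, $N\Psi_1$ is monotone and changes by more than $1$ on either side of $x$. So $x$ lies in a horizontal interval on which $N\Psi_1$ runs between two consecutive integers. This interval has length at most $2^{-a_n^{3/4}}$. By \eqref{distortion}, the mean of $\theta_0\circ\Psi$ over it is $O(2^{-n_0})$. Any two such intervals coincide or have disjoint interiors. Therefore
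\[
\|M_n(\theta_0\circ\Psi)\|_1\le1-|\Omega|+C2^{-n_0}+C2^{-a_n^{3/4}}\exp(a_n^{7/10}).
\]
We take the expectation and use $|\theta|\le1$. This gives (ii), provided that $|\Omega|$ is close to $1$ and $n_0,n$ are large.\qed

\section{Proof of Theorem \ref{stage}}\label{s4}

We abbreviate
\[
r=r_n,\qquad r'=a_{n+3}^{1/2}\delta_n,\qquad b=b_{n+1},\qquad q=a_{n-1}^2,\qquad L=2a_{n-2}^3a_n.
\]
The symbol $O^*(s)$ denotes a quantity bounded by $a_{n+4}^Cs$. Thus $O^*(\beta^c)$ is small for each fixed $c>0$. A field is \emph{negligible} if its $H^m$-norm is at most $C_m\exp(-a_{n+3}^{1/7})$ for all $m$. Part 3 of the stage is identified with an interval $[0,T]$. We have $LT\le a_{n-2}^7a_{n-1}\ll q$.

\subsection{Seeds}

Tile the plane by dyadic squares of a fixed side in $[R_n/8,R_n/4]$. A square $Q$ with center $x_Q$ is \emph{seeded} if $Q\subset\Omega_{n+1}$ and all points of $x_Q+\cS_n$ are regular for $V$.

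For such a square, call a slot of part 3 \emph{active} if $x_Q+S\in P_n$. By Section \ref{schedule}, there are $J_Q=2J-1+\iota_{n+1}(x_Q)$ active slots. Their types alternate, and the last one has type $\iota_{n+1}(x_Q)$. Let $e_j$ and $K_j$ be the normal and the number $K_*$ of the $j$-th wave. Set
\[
e_0=e_1^\perp,\qquad c_j=|e_j^\perp\cdot e_{j-1}|\ge\tfrac12,\qquad\Gamma_j=\prod_{i=1}^jc_iK_i,\qquad\lambda=\Gamma_{J_Q}\delta_{n+1}.
\]
The wavelength $\lambda$ depends on $Q$ and compensates for the stretching expected there. By \eqref{J},
\begin{equation}\label{lambda}
4a_{n-2}^2\le\log(1/\lambda)\le4a_{n-2}^2+C(J+\log K)=o(\log(1/\delta_{n+1})).
\end{equation}

Let $\chi_Q$ be a cutoff at scale $r'$ that vanishes within $3r'$ of $Q^c$ and equals $1$ at distance at least $4r'$ from $Q^c$. Let $\Xi$ be the primitive of $\Theta_{n+1}$ with mean zero. Define
\[
w_Q(0)=\nabla^\perp\big(b\lambda\,\chi_Q\,\Xi(e_0\cdot x/\lambda)\big),\qquad w(0)=\sum_{Q\text{ seeded}}w_Q(0).
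\]
By \eqref{lambda}, $\|w(0)\|_{C^m}\le C_m\delta_{n+1}^{1/2}$ for all $m$. During the pause, we raise $w$ smoothly from $0$ to $w(0)$. Since $X=0$, the supports of $V$ and $W$ are disjoint. So the only residual is $\partial_tw$, and it obeys (c).

\subsection{A system with a pressure of finite range}

Let $\rho$ be a radial mollifier supported in $\bb_r$. Let $\mathsf N$ be the Newtonian kernel minus its convolution with $\rho$. Then $\mathsf N$ is supported in $\overline\bb_r$, and $\Delta\mathsf N*f=f-\rho*f$. Put
\[
\mathbb Qf=\mathbb P(f-\rho*f)=\nabla^\perp\mathsf N*\curl f.
\]
On $[0,T]$ we solve
\begin{equation}\label{model}
\partial_tv+\mathbb Q[W\cdot\nabla v]=0,\qquad\partial_tw+\mathbb Q[U\cdot\nabla w]=0,\qquad v(0)=V.
\end{equation}
For divergence-free $f$ and $g$,
\begin{equation}\label{Q}
\mathbb Q[f\cdot\nabla g]=f\cdot\nabla g+\nabla\pi(f,g)-\rho*(f\cdot\nabla g),\qquad\pi(f,g)=-\mathsf N*(\partial_if_j\partial_jg_i).
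\end{equation}
Note that $\partial_if_j\partial_jg_i=\dv(g\cdot\nabla f)=\dv\dv(f\otimes g)$. The operator $\nabla^2\mathsf N*$ has norm at most $Cs$ on $L^s$ for $2\le s<\infty$.

The system \eqref{model} differs from the Elsasser system by shifts and smoothing terms. The usual energy method gives local smooth solutions, which depend smoothly on parameters and persist while they are Lipschitz. Suppose that
\begin{equation}\label{apriori}
\|v\|_\infty+\|w\|_\infty\le2a_{n+3}^{1/4}\delta_n,\qquad\|\nabla v\|_\infty+\|\nabla w\|_\infty\le3a_{n+1}^2.
\end{equation}
Then the $H^m$-norms grow at a rate at most $C_ma_{n+1}^2$. So they stay below $\frac12\exp(\bar C_ma_{n+2})$ if $\bar C_m$ is large.

We write $w=\sum w_Q$, where each $w_Q$ solves the linear equation $\partial_tw_Q+\mathbb Q[U\cdot\nabla w_Q]=0$. Induction on $m$ in this equation gives $\|w_Q\|_{H^m}\le\exp(C_ma_{n+2})$.

\begin{lmm}\label{local}
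Assume \eqref{apriori}. Then the $L^2$-norms of $v$, $w$, and $w_Q$ change at most by a factor $1+O(a_{n+3}^{-1/12})$. The stream function of each of these fields is negligible outside the $r'$-neighborhood of its initial support.
\end{lmm}

\begin{proof}
Consider $w_Q$; the other cases are identical. Let $\varpi>0$ be a bounded weight with $|\nabla\varpi|\le\varpi/r$. Since $\mathsf N$ and $\rho$ have range $r$, a decomposition into squares of side $r$ gives
\[
\|\varpi\pi(U,w_Q)\|_2+r\|\varpi\,\rho*(U\cdot\nabla w_Q)\|_2\le C\|U\|_\infty\|\varpi w_Q\|_2.
\]
Multiplying the equation by $\varpi^2w_Q$ and using \eqref{Q}, we get
\[
\big|\tfrac d{dt}\|\varpi w_Q\|_2\big|\le Cr^{-1}\|U\|_\infty\|\varpi w_Q\|_2.
\]
The choice $\varpi=1$ gives the first claim. Next take truncations of $\exp(\mathrm{dist}/r)$, with the distance measured from the initial support. Beyond the distance $r'/2$, the $L^2$-norm is then at most $C\exp(-a_{n+3}^{1/6}/2)$. Interpolation with the bounds above controls all derivatives. Finally, the time derivative of the stream function is $-\mathsf N*\curl(U\cdot\nabla w_Q)$.
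\end{proof}

\subsection{Suppressing the back-reaction}

That the relative motion of Alfv\'en waves weakens their interaction is an idea from turbulence theory \cite{Kr}. Here we need it in the Lipschitz norm. With a large absolute constant $C_0$, put
\[
\kappa(t)=\exp(-2a_{n-2}^2-C_0Lt)\ge e^{-q/2}.
\]

\begin{lmm}\label{freeze}
The jitters can be chosen successively, without knowledge of future offsets, so that the following holds. If $\|\nabla w\|_\infty\le a_{n+1}^2$ at the start of a tick and of all earlier ticks, then the solution exists until the end of this tick, and it obeys \eqref{apriori} and
\begin{equation}\label{frozen}
\|v-V\|_\infty+\|w\|_\infty\le\delta_{n+1}^{1/5},\quad\|\nabla(v-V)\|_\infty\le\beta^{1/5},\quad\|\nabla^2v\|_4+\|\nabla^2w\|_4\le C/\kappa.
\end{equation}
\end{lmm}

\begin{proof}
We argue by induction over the ticks. Let $t_0$ be the start of the current one, and define
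\[
\nn f=\|f\|_\infty+\kappa(t_0)\|f\|_{W^{1,4}}.
\]
This is an algebra norm, and $\|f\|_q\le C\nn f$. Comparing $f$ with its averages over discs of radius $e^{-2q}$ gives
\begin{equation}\label{log}
\|f\|_\infty\le C(\|f\|_q+e^{-q}\|\nabla f\|_4).
\end{equation}
Hence $\mathbb Q$ and $\nabla^2\mathsf N*$ have norm at most $Cq$ with respect to $\nn\cdot$.

\emph{Step 1. Bounds for an arbitrary jitter.} At time $t_0$, we have $\nn{\nabla v}+\nn{\nabla w}\le Ca_{n+1}^2$. As long as \eqref{apriori} holds, $\|w\|_2\le C\delta_{n+1}^{1/2}$. So the mollified terms in \eqref{Q} are $O(\beta)$ in all norms used below. Differentiating \eqref{model}, we obtain
\begin{equation}\label{material}
\nn{(\partial_t+W\cdot\nabla)\nabla v}+\nn{(\partial_t+U\cdot\nabla)\nabla w}\le Cq\nn{\nabla v}\nn{\nabla w}+1.
\end{equation}
Thus $\nn{\nabla v}$, $\nn{\nabla w}$, and the two Lipschitz norms change by $O^*(\beta)$ during the tick.

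Moreover, $\|\partial_tv\|_2\le C\|w\|_2\|\nabla v\|_\infty$. The inequality $\|f\|_\infty^2\le C\|f\|_2\|\nabla f\|_\infty$ now gives the first bound in \eqref{frozen}. Hence the solution exists on the tick and obeys \eqref{apriori}, for every $|h|\le\delta_n^2$.

\emph{Step 2. Dependence on the jitter.} Let a dot denote $\partial/\partial h_i$. Then $\dot v(t_0)=\dot w(t_0)=0$ and
\[
\partial_t\dot v+\mathbb Q[W\cdot\nabla\dot v]=-\mathbb Q[\dot W\cdot\nabla v],\qquad\dot W=(\dot w-\chi\partial_iw)(\cdot-X).
\]
The equation for $\dot w$ is analogous. In \eqref{Q}, we write the pressure as $-\mathsf N*\dv(\dot v\cdot\nabla W)$. The mollified term is bounded by $Cr^{-1}\|W\|_\infty\nn{\dot v}$. No derivative is lost, and the transport estimate gives
\[
\nn{\dot v}+\nn{\dot w}=O^*(\beta).
\]
Let $\Phi_t$ be the flow of $W$, starting at time $0$. Since $\Phi_{t_0}$ does not depend on $h$, we also get $\|\dot\Phi_t\|_\infty=O^*(\beta)$.

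\emph{Step 3. Averaging.} Let $\mathbb E$ denote the average over $h$ with respect to a standard mollifier of radius $\delta_n^2$. Put $\Upsilon=\Phi_t-X$, which preserves area for every $h$. On the plateau, for $f=w$ and for $f=\nabla w$,
\[
\partial_{h_i}(f\circ\Upsilon)=\dot f\circ\Upsilon-(\partial_if)\circ\Upsilon+((\nabla f)\circ\Upsilon)\,\dot\Phi_t.
\]
We average this identity and integrate by parts in $h$ on the left, at the cost of a factor $C\delta_n^{-2}$. This cost is harmless. Indeed, $\|w\|_\infty\le\delta_{n+1}^{1/5}$, and
\[
\kappa\|\nabla w\|_4\le C\kappa\|w\|_2^{2/5}\|\nabla^2w\|_4^{3/5}=O^*(\delta_{n+1}^{1/5}).
\]
Consequently,
\begin{equation}\label{mean}
\|\mathbb E[(\nabla W)\circ\Phi_t]\|_\infty+\kappa\|\mathbb E[(\nabla^2W)\circ\Phi_t]\|_4=O^*(\beta).
\end{equation}

\emph{Step 4. Selection.} Let $\zeta=\curl v$, and define
\[
\Sigma(t)=(\zeta,\nabla\zeta)(t)\circ\Phi_t-(\zeta,\nabla\zeta)(0),\qquad\|\Sigma\|^2=\|\Sigma_1\|_q^2+\kappa^2\|\Sigma_2\|_4^2.
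\]
Up to the mollified term, $(\partial_t+W\cdot\nabla)\zeta$ is bilinear in $\nabla v$ and $\nabla W$. Likewise, $(\partial_t+W\cdot\nabla)\nabla\zeta$ consists of products $\nabla^2v\,\nabla W$ and $\nabla v\,\nabla^2W$.

By \eqref{material}, $(\nabla v)\circ\Phi_t$ differs from its value at $t_0$ by $O^*(\beta)$ in $L^q\cap L^\infty$. The same holds for $\kappa(t_0)(\nabla^2v)\circ\Phi_t$ in $L^4$. The values at $t_0$ do not depend on $h$. By \eqref{mean}, the increment $\Sigma'(h)$ of $\Sigma$ over the tick therefore satisfies
\[
\|\Sigma'(h)\|=O^*(\beta),\qquad\|\mathbb E\Sigma'\|=O^*(\beta^{3/2}),
\]
where the second bound includes the time outside the plateau.

For $s\ge2$, the second derivative of $\|\cdot\|_s^2$ in a direction $g$ is at most $2(s-1)\|g\|_s^2$ (see \cite{Pi}). As long as $\|\Sigma(t_0)\|\le1$, it follows that
\[
\mathbb E\|\Sigma(t_0)+\Sigma'\|^2\le\|\Sigma(t_0)\|^2+O^*(\beta^{3/2}).
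\]
We select an $h$ that does at least as well as the average. There are at most $1/\beta$ ticks, and $\kappa$ decreases. Hence $\|\Sigma(t)\|=O^*(\beta^{1/4})$ at all times reached so far.

\emph{Step 5. Closing the induction.} We have $|\Phi_t-\mathrm{id}|\le\delta_{n+1}^{1/5}$, and $\zeta(0)$ has $C^{1/2}$-norm at most $C\exp(a_{n-2}^2)$. So Step 4 yields
\[
\|\zeta(t)-\zeta(0)\|_q+\kappa\|\nabla^2v\|_4=O^*(\beta^{1/4}).
\]
The Calder\'on--Zygmund inequality and \eqref{log} give the second bound in \eqref{frozen}. In particular, $\|\nabla v\|_\infty\le L$. Finally,
\begin{equation}\label{high}
\tfrac d{dt}\|\nabla\curl w\|_4\le C_0L\|\nabla\curl w\|_4+C\|\nabla^2v\|_4\|\nabla w\|_\infty+1.
\end{equation}
Therefore $\frac d{dt}(\kappa\|\nabla\curl w\|_4)\le1$, which gives the third bound.
\end{proof}

The estimate \eqref{high} also holds for $w_Q$. Together with $\|\nabla w_Q\|_\infty\le C\|w_Q\|_2^{1/5}\|\nabla^2w_Q\|_4^{4/5}$, it yields $\|\nabla^2w_Q\|_4\le e^{Cq}$.

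\subsection{Stretching of one seed}

Let $\cR=\nabla^\perp|D|^{-1}$. A divergence-free field $w\in L^2$ equals $\cR\vartheta$, where $\vartheta=\cR^*w$. The next lemma shows that $\vartheta$ is almost a passive scalar. Put
\[
\cE(U,\vartheta)=\cR^*(U\cdot\nabla\cR\vartheta)-U\cdot\nabla\vartheta,
\]
and denote homogeneous Littlewood--Paley pieces by subscripts.

\begin{lmm}\label{comm}
Let $U$ be bounded and divergence-free, $\Lambda\ge1$, and $\alpha\ge e^{-q}$. Suppose that $\|\nabla U_l\|_\infty\le CL$ for all $l$, and that $\|\nabla U_l\|_\infty\le\min\{\alpha,e^q2^{-l/2}\}$ when $2^l\ge\Lambda$. Then
\begin{align*}
\|\cE\|_\infty&\le CL(\Lambda\|\vartheta\|_2\|\vartheta\|_\infty)^{1/2}+Cq\alpha\|\vartheta\|_\infty,\\
\|\nabla\cE\|_\infty&\le CL(\Lambda\|\vartheta\|_\infty\|\nabla\vartheta\|_\infty)^{1/2}+Cq^2\alpha\|\vartheta\|_{W^{1,\infty}}.
\end{align*}
\end{lmm}

\begin{proof}
We claim that
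\[
\|\cE(U_l,\vartheta_j)\|_\infty\le C2^{-|l-j|}\|\nabla U_l\|_\infty\|\vartheta_j\|_\infty.
\]
At frequencies $k'$ of $U$ and $k$ of $\vartheta$, the symbol of $\cE$ is $i(\widehat U(k')\cdot k)(\cos\gamma-1)$, where $\gamma$ is the angle between $k$ and $k+k'$. If $l\le j-3$, then $4^{j-l}(\cos\gamma-1)$ is smooth in $(2^{-l}k',2^{-j}k)$, with uniform bounds. Its localized kernel is integrable, and the claim follows. If $l\ge j+3$, the output has frequency about $2^l$, and we bound both terms of $\cE$ by $C2^j\|U_l\|_\infty\|\vartheta_j\|_\infty$. If $|l-j|\le2$, the same bound follows from the divergence form, since $\cR^*\dv$ has norm $O(2^j)$ on bounded functions with frequencies $O(2^j)$.

A gradient costs a factor $C\max\{2^l,2^j\}$. For $2^l<\Lambda$, we sum using
\[
\|\vartheta_j\|_\infty^2\le C\min\{2^j\|\vartheta\|_2\|\vartheta\|_\infty,\ 2^{-j}\|\vartheta\|_\infty\|\nabla\vartheta\|_\infty\}.
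\]
For $2^l\ge\Lambda$, the two sums over $j$ are at most $C\|\vartheta\|_\infty$ and $C(l+1)\|\vartheta\|_{W^{1,\infty}}$, respectively. The sums over $l$ converge geometrically beyond $l=4q$.
\end{proof}

Fix a seeded square $Q$ and a time interval on which \eqref{apriori} and \eqref{frozen} hold.

\paragraph{Step 1. Localization.} On the plateaus, let $U^0=V_{x_Q+S}(\cdot+X)$. At other times, let $U^0=0$. Take the stream function of $U-U^0$ that vanishes at $x_Q$, and cut it off between the radii $R_n/3$ and $R_n/2$ around $x_Q$. Adding the resulting field to $U^0$ defines $\widetilde U$, which equals $U$ in $\bb(x_Q,R_n/3)$. By \eqref{regular} and \eqref{frozen}, the following hold on all of $\R^2$:
\begin{itemize}
\item $|\nabla\widetilde U|\le CL$ and $\|\nabla\widetilde U\|_{C^{1/2}}\le Ce^{q/2}$;
\item $|\nabla(\widetilde U-U^0)|\le Ca_n/a_{n+1}$ on the plateaus;
\item for all $x,x'$,
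\begin{equation}\label{modulus}
|\nabla\widetilde U(x)-\nabla\widetilde U(x')|\le C\beta^{1/5}+C\exp(a_{n-2}^2)|x-x'|^{1/2}.
\end{equation}
\end{itemize}
The function $\vartheta=\cR^*w_Q$ solves
\begin{equation}\label{vartheta}
(\partial_t+\widetilde U\cdot\nabla)\vartheta=-\cE(\widetilde U,\vartheta)+g.
\end{equation}
By Lemma \ref{local}, $g$ equals $\cR^*\rho*(U\cdot\nabla w_Q)$ up to a negligible term. Since $\|w_Q\|_2\le CbR_n$, we have $\|g\|_\infty+\delta_n\|\nabla g\|_\infty\le Ca_{n+3}b$.

Let $\widetilde\Theta=|D|\Xi$. Its derivative is the conjugate function of $\Theta_{n+1}'$, so $|\widetilde\Theta'|\le C\log a_{n+2}$. Expanding $\Xi$ in a Fourier series and using $\big||k+k'|-|k|\big|\le|k'|$, we find
\begin{equation}\label{initial}
\vartheta(0)=b\chi_Q\widetilde\Theta(e_0\cdot x/\lambda)+g_0,\qquad\|g_0\|_\infty+\lambda\|\nabla g_0\|_\infty=O^*(b\lambda/\delta_n).
\end{equation}

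\paragraph{Step 2. Amplitude.} Apply Lemma \ref{comm} with $\Lambda=a_{n+1}^3/\delta_n$. We may take $\alpha=Ca_n/a_{n+1}$ on the plateaus and $\alpha=CL$ elsewhere. Then $\int q\alpha\,dt\ll1$, and \eqref{vartheta} gives
\begin{equation}\label{amplitude}
\|\vartheta\|_\infty\le a_{n+3}^Cb.
\end{equation}

\paragraph{Step 3. Propagators.} Let $G(t,s)$ be the propagator of $k'=-(\nabla\widetilde U)^Tk$ along a trajectory of $\widetilde U$. Part (i) of Lemma \ref{slot} holds along every such trajectory, with the same proof. We merge the inactive slots with adjacent active ones. The $j$-th active slot then contributes
\begin{equation}\label{Gj}
G_j=\mathrm{Id}-\sigma_je_j\otimes e_j^\perp+O(a_{n+1}^{-1/2}),\qquad|\sigma_j|\le K_j.
\end{equation}
Expand $G_j\cdots G_{l+1}$ into the rank-one terms and the bounded remainders. The product of all rank-one terms has norm at most $2\Gamma_j/\Gamma_l$. Each replacement by a remainder multiplies this bound by at most $C/K$. Since $J\ll K$, we obtain
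\begin{equation}\label{upper}
|G(t,0)|\le C\Gamma(t),\qquad|G(t,s)|\le CK\,\Gamma(t)/\Gamma(s),
\end{equation}
where $\Gamma(t)=\Gamma_j$ if exactly $j$ active slots have begun by time $t$. If $|\sigma_j|=K_j$ for all $j$, the same expansion gives
\begin{equation}\label{sharp}
G(T,0)e_0=\pm\Gamma_{J_Q}\big(e_{J_Q}+O(J/K)\big).
\end{equation}

\paragraph{Step 4. Gradient.} By \eqref{modulus}, Lemma \ref{comm} also applies with $\Lambda=\exp(3a_{n-2}^2)$ and $\alpha=C\beta^{1/5}$. In view of \eqref{lambda} and \eqref{amplitude},
\[
\|\nabla\cE\|_\infty+\|\nabla g\|_\infty=O^*(\beta^{1/5})\,(\|\nabla\vartheta\|_\infty+b/\lambda).
\]
Differentiate \eqref{vartheta}, use \eqref{upper}, and apply Gr\"onwall's inequality to $\|\nabla\vartheta\|_\infty/\Gamma(t)$. Along every trajectory, this gives
\begin{equation}\label{track}
\nabla\vartheta(t,x(t))=G(t,0)\nabla\vartheta(0,x(0))+O^*(\beta^{1/5})\,b\,\Gamma(t)/\lambda.
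\end{equation}
Since $b\Gamma(T)/\lambda=a_{n+1}$, we have $\|\nabla\vartheta\|_\infty\le Ca_{n+1}\log a_{n+2}$.

To return to $w_Q$, let $f$ be bounded with $\|\nabla f\|_{C^{1/2}}\le e^{Cq}$, and let $\delta_{n+1}\le s\le1$. Then
\begin{equation}\label{riesz}
|\nabla\cR f(x)|\le C\big(q\|\nabla f\|_{L^\infty(\bb(x,s))}+\|f\|_\infty/s+e^{-q}\big).
\end{equation}
To see this, split the Riesz kernel at the radii $e^{-C'q}$ and $s$. Use the H\"older bound in the inner part, and integrate by parts in the outer part. Taking $s=1$, we get
\[
\|\nabla w_Q\|_\infty\le Cqa_{n+1}\log a_{n+2}\ll a_{n-1}^3a_{n+1}.
\]
Summing Littlewood--Paley pieces also gives
\[
\|w_Q\|_\infty\le C(\|\vartheta\|_2+q\|\vartheta\|_\infty+e^{-q}\|\nabla\vartheta\|_\infty)\le a_{n+3}^Cb\ll a_{n+4}^{1/4}\delta_{n+1}.
\]

Each $w_Q$ is negligible outside $Q$, and there are at most $\delta_n^{-2}$ squares. So the last two bounds hold for $w$. In particular, the hypothesis of Lemma \ref{freeze} is satisfied at the start of the next tick. \emph{Hence all the above estimates hold on $[0,T]$, for every choice of the offsets.}

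\paragraph{Step 5. The final state is locally a plane wave.} Let $\widetilde\Psi$ be the inverse of the flow of $\widetilde U$ at time $T$, and put
\[
\varphi=e_0\cdot\widetilde\Psi/\lambda,\qquad k=\nabla\varphi=G(T,0)e_0/\lambda.
\]
Let $Q^\circ$ be the set of points at distance at least $6r'$ from $Q^c$. Fix $x_0\in Q^\circ$ and $s=a_{n+4}^2\delta_{n+1}$.

By \eqref{upper}, backward trajectories from $\bb(x_0,2s)$ stay within $O^*(\lambda)$ of each other. They move less than $r$, so they end where $\chi_Q=1$. By \eqref{modulus} and \eqref{lambda}, the matrices $\nabla\widetilde U$ along them differ by $O(\beta^{1/5})$. Variation of constants gives
\[
|k-k(x_0)|=O^*(\beta^{1/5})/\delta_{n+1}\quad\text{in }\bb(x_0,2s).
\]
Let $\varphi_0$ be the affine approximation of $\varphi$ at $x_0$. By \eqref{initial} and \eqref{track}, the gradient of $f=\vartheta(T)-b\widetilde\Theta(\varphi_0)$ is $O^*(\beta^{1/5})$ in this disc. Now apply \eqref{riesz} and \eqref{amplitude}. For a constant vector $c(x_0)$, we obtain in $\bb(x_0,2R_{n+1})$ the representation
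\begin{equation}\label{plane}
w_Q(T)=b\,\Theta_{n+1}(\varphi_0)\frac{k(x_0)^\perp}{|k(x_0)|}+c(x_0)+g_1,\qquad|g_1|+\delta_{n+1}|\nabla g_1|\le a_{n+4}^{-1/2}b.
\end{equation}

\subsection{Choice of the offsets}

It remains to arrange that, for most $x_0$, the vector $k(x_0)$ has the right size and direction and the drift $c(x_0)$ is small. For the drift we need an exceptional set much smaller than the set of particles that meet a corner. We therefore show that such particles resume stretching quickly.

Draw the offsets independently and uniformly from a sufficiently fine finite grid in $\bb_r$. Fix a particle starting in a seeded square, and let $k_j=G_j\cdots G_1e_0$. Call an active slot \emph{clear} if the phase condition of Lemma \ref{slot}(ii) holds. The disc $\bb_r$ spans at least $a_{n+3}^{1/3}$ wavelengths. So, conditionally on the past, a slot fails to be clear with probability at most $p_0=Ca_n/a_{n+1}$. It is clear with either prescribed sign with probability at least $1/3$.

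Call $k_j$ \emph{aligned} if $|e_j^\perp\cdot k_j|\le10|k_j|/K$. The vector $k_0=e_0$ is aligned. From \eqref{Gj} we read off three facts.
\begin{itemize}
\item If $k_{j-1}$ is aligned and the slot is clear, then $k_j$ is aligned and $|k_j|\ge c_jK_j(1-C/K)|k_{j-1}|$.
\item For any $k_{j-1}$, one of the two signs of a clear slot makes $k_j$ aligned. It is the sign for which the two contributions to $e_j\cdot k_j$ add up.
\item In every case, $|k_j|\ge|k_{j-1}|/(3K)$.
\end{itemize}
Let $D_j$ count the slots among the first $j$ to which the first fact does not apply, and put $D=D_{J_Q}$. Then
\[
|k_{J_Q}|\ge\tfrac12K^{-3D}\Gamma_{J_Q},\qquad\mathrm{Prob}(D\ge1)\le2Jp_0.
\]
Let $A_j=(5/4)^{D_j}$ if $k_j$ is aligned, and $A_j=3(5/4)^{D_j}$ otherwise. Since $\frac54(\frac13+2)<3$, the conditional expectation of $A_j$ is at most $(1+4p_0)A_{j-1}$. Hence $(5/4)^D$ has expectation at most $2$, and
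\[
\mathrm{Prob}(D>20\log a_{n+2})\le2a_{n+2}^{-4}.
\]
Note that $K^{60\log a_{n+2}}\ll a_{n+3}$. We integrate over the particles and use area preservation. There is then a choice of offsets for which, within the union of the sets $Q^\circ$,
\begin{equation}\label{areas}
|\{D\ge1\}|\le a_{n+1}^{-1/2},\qquad|\{\delta_{n+1}|k|<1/a_{n+3}\}|\le Ca_{n+2}^{-4}.
\end{equation}
We fix this choice.

To estimate the drift, let $\mu=\int_0^1\Theta_{n+1}^2$. By Lemma \ref{local},
\[
\|w_Q(T)\|_2^2\le b^2|Q|(\mu+a_{n+2}^{-4}).
\]
If $\delta_{n+1}|k(x_0)|\ge1/a_{n+3}$, then $\bb(x_0,R_{n+1})$ spans at least $a_{n+4}/a_{n+3}$ wavelengths. By \eqref{plane}, the mean of $|w_Q(T)|^2$ over this disc is at least
\[
b^2(\mu-a_{n+2}^{-4})+\tfrac12|c(x_0)|^2.
\]
Integrate over these $x_0$ and sum over $Q$. By \eqref{areas} and $|Q\setminus Q^\circ|\le Ca_{n+3}^{-1/2}|Q|$, the integral of $|c|^2$ over these points is at most $Cb^2a_{n+2}^{-4}$. So $|c|\le b/(2a_{n+2})$ outside a set of area $Ca_{n+2}^{-2}$.

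Call $x_0\in Q^\circ$ \emph{fine} if this bound holds and $D=0$. The points of seeded squares that are not fine have total area at most $2a_{n+1}^{-1/2}$. At a fine point, \eqref{sharp} applies. Since $J/K\ll n^{-2}$, the first term in \eqref{plane} is then an $(n+1)$-wave of the type of the last active slot, which is $\iota_{n+1}(x_Q)$. Thus all points within $R_{n+1}$ of a fine point are regular for $w(T)$, with room to spare in \eqref{regular}.

\subsection{Conclusion}

Cut off the stream functions of $v$ and of each $w_Q$ between the distances $r'$ and $2r'$ from their initial supports. By Lemma \ref{local}, the changes and their time derivatives are negligible. For the resulting fields, take $\pi=\pi(W,v)$ as in \eqref{Q}. Up to negligible terms, the residuals in (c) are $\rho*(W\cdot\nabla v)$ and $\rho*(U\cdot\nabla w)$. Their $C^m$-norms are at most
\[
C_mr^{-m-1}\|v\|_\infty\|w\|_\infty\le C_m\delta_n^{-m-1}\delta_{n+1}^{1/5}\longrightarrow0.
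\]

Near $t=0$ we have $X=0$, and the solution of \eqref{model} is constant. So part 3 joins smoothly to the pause. Near $t=T$ we again have $X=0$, and the truncated fields have disjoint supports. Hence $\pi=0$ there, and the residuals reduce to $\partial_tv$ and $\partial_tw$, which are negligible by \eqref{model}. A smooth time change with derivative in $[0,1]$ makes both fields constant near the end and keeps the residuals negligible. The corresponding change of $w(T)$ is negligible too.

This proves (a) and (c). Part (b) follows from \eqref{frozen} and from Step 4 of the stretching argument. Together with the $H^m$-bounds following \eqref{apriori}, it shows that $V_{n+1}$ is an $(n+1)$-mixer.

Let $E_{n+1}$ be the set of irregular points of $V_{n+1}$ in seeded squares. Its $R_{n+1}$-neighborhood contains no fine point, so it has area at most $3a_{n+1}^{-1/2}\le1/a_n$. Points outside $P_{n+1}$ are regular, because the support of $V_{n+1}$ keeps a distance $r'$ from the complement of the seeded squares. Any other irregular point lies in an unseeded square contained in $P_{n+1}$. Up to grid lines, which we add to $E_{n+1}$ at the cost of an area $CR_{n+1}/R_n$, such a square lies in $\Omega^c$, in some $Z_j$ with $j\le n$, or in $I(V)-\cS_n+\bb_{R_n/5}$. This proves (d).\qed

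\end{document}
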